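\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Characteristic Polynomials and Multifractality\\
at a Hierarchical Anderson Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ultrametric ensemble is a Gaussian matrix of size $N=2^n$ in which the variance of an entry depends on the distance $d$ between its indices in a binary tree. The Anderson transition is expected when the variance decays as $4^{-d}$. Fyodorov, Ossipov and Rodriguez predicted that the eigenvectors are then multifractal for every strength of the coupling, and computed the fractal dimensions $D_q$ to first order in a weak coupling. We prove multifractality with no small or large parameter. For real or complex entries, for every coupling, and at every energy where the density of states is positive, the disorder-averaged dimensions satisfy
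$c\,q^{-1/2}\le D_q\le C q^{-1/2}$ for all $q>1$, as $N\to\infty$.
Hence they are positive and take infinitely many values, and the multifractal spectrum is never linear, parabolic or terminated. The ensemble is an iteration of Dyson's Brownian motion. We describe the eigenvalues by the entire function that vanishes on them, and turn the uncontrolled part of its logarithmic derivative into a drift.
\end{abstract}

\section{Introduction}

\subsection{The Ultrametric Ensemble: Random Hopping with Critical Decay}

At an Anderson transition the eigenvectors are expected to be multifractal: different moments of their intensity scale with different dimensions. This is a basic prediction of the physical theory \cite{EM08}. It rests on perturbative expansions and numerical work, much of it done for the power-law random band matrices of \cite{MFDQS96} and for their hierarchical version \cite{FOR09}. We study the hierarchical version.

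Let $N=2^n$. For $x,y\in\{1,\dots,N\}$, let $d(x,y)$ be the least $r\ge0$ such that $x$ and $y$ lie in the same block of the partition into consecutive blocks of length $2^r$. The {\it ultrametric ensemble} $\widehat H_n$ is the real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix with independent centered Gaussian entries on and above the diagonal, of variance $\sigma(d(x,y))$. Complex entries are rotation invariant. We assume that $\sigma(d)>0$ for all $d\ge 0$, and that for some $g>0$
\begin{equation}
\sigma(d)=\tfrac43\,g\,4^{-d}\qquad\mbox{for all sufficiently large } d.
\label{crit}
\end{equation}
This is the critical decay. The original model of \cite{FOR09} is $\sigma(0)=W^2$ and $\sigma(d)=J^24^{1-d}$ for $d\geq 1$. A profile that is constant up to a large distance, and so has a large bandwidth, is also allowed.

Let $\psi_\lambda$ be the normalized eigenvector with eigenvalue $\lambda$, and let $\rho_n$ be the mean density of eigenvalues. As in \cite{FOR09}, the averaged moments $I_q$ and the {\it fractal dimensions} $D_{q,n}$ at the energy $E$ are defined by
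\begin{equation}
I_q(E)=\frac{1}{N\rho_n(E)}\,
\E\sum_{\lambda}\delta(E-\lambda)\sum_{x}|\psi_\lambda(x)|^{2q}
=N^{-(q-1)D_{q,n}(E)} .
\label{Iq}
\end{equation}
Localized states give $D_q=0$ and uniformly extended states give $D_q=1$. States spread evenly over $N^D$ sites give $D_q=D$. {\it Multifractality} means that $D_q$ depends on $q$.

Fyodorov, Ossipov and Rodriguez \cite{FOR09} predicted multifractality for every ratio $J/W$. An expansion in the spirit of Levitov \cite{Lev90} and of Mirlin and Evers \cite{ME00} gave them, for fixed $q$ and $J/W\to0$,
\begin{equation}
D_q\approx \mbox{const.}\times\frac JW\,\frac{\Gamma(q-1/2)}{\Gamma(q)}.
\label{FOR}
\end{equation}
For power-law band matrices of large bandwidth, another expansion gives $D_q\approx1-\gamma q$ with a small $\gamma$ \cite{ME00}. Neither expansion applies at intermediate coupling, or to large $q$ at fixed coupling.

The rigorous results on the ensemble lie on the two sides of the transition. For $\sigma(d)\asymp2^{-(2+\epsilon)d}$, von Soosten and Warzel proved localization and Poisson statistics when $\epsilon>0$ \cite{vSW18}. They proved delocalization and Wigner--Dyson statistics in the bulk when $-1<\epsilon<-1/2$ \cite{vSW19}. For power-law band matrices, Fan, Yang and Yin have obtained lower bounds on localization lengths \cite{FYY26}. We know of no published proof of multifractality for either critical model.

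In this paper we prove that
\begin{equation}
c\,q^{-1/2}\le\liminf_{n\to\infty}D_{q,n}(E)
\le\limsup_{n\to\infty}D_{q,n}(E)\le C\,q^{-1/2},\qquad q>1,
\label{main}
\end{equation}
for every profile (\ref{crit}) and every $E$ in the bulk. Thus the eigenvectors are multifractal at every coupling. The power $q^{-1/2}$ that appears in (\ref{FOR}) is the true order of $D_q$, even at large bandwidth.

\subsection{Eigenvector Moments and Entire Functions}

The ensemble is built by repeating one operation: take the direct sum of two independent copies, and run Dyson's matrix Brownian motion \cite{Dys62} for a time of the order of the level spacing. Large moments come from rare histories in which an eigenvector stays concentrated through all the steps. Along such a history the neighboring eigenvalues are not typical. We therefore need to control Dyson's dynamics from configurations that we cannot choose.

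Katori and Tanemura \cite{KT09,KT10} treated a related problem for infinitely many particles. They encode the initial configuration $\{\mu_j\}$ in an entire function $f$ with these zeros. For an asymmetric configuration the sum $\sum_j1/\mu_j$ diverges. But multiplying $f$ by an exponential $e^{dz}$ only adds a drift to the particles. The divergent sum can thus be traded for a drift, and what remains is an absolutely convergent canonical product.

We find the same structure in the eigenvector moments. Let $f$ be the characteristic polynomial of the matrix with one eigenvector $\psi$ removed, and let $s$ be the variance of the Gaussian perturbation. If $\psi$ has eigenvalue $\lambda_0$, then its overlap with a new eigenvector at the energy $x$ has a $2q$-th moment bounded below essentially by
\begin{equation}
\left|\frac{f(x)}{f(x+i\eta)}\right|^{\beta}
\exp\left\{-\frac1{2s}\Big(x-\lambda_0-s\re\frac{f'}{f}(x+i\eta)\Big)^2\right\},
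\qquad \eta\asymp\sqrt{qs}
\label{idea}
\end{equation}
(Lemma \ref{lem:product}). A factor $e^{dz}$ with real $d$ leaves the ratio unchanged and only translates the Gaussian. So the conditionally convergent sum $\re f'/f$ costs nothing, provided that the eigenvalue is allowed to drift. The cost lies in the product $\prod_j(1+\eta^2/(\mu_j-x)^2)^{-\beta/2}$, to which about $\sqrt q$ zeros contribute. This is the origin of (\ref{main}). For one bound we keep the product under control in the drifting frame. For the other we integrate over all frames, and the drift is then dominated by a dissipation.

Some other tools are borrowed. The recursive description of the ensemble and the use of resolvents along the flow come from \cite{vSW18,vSW19,vSW19b}. Rank-one spectral averaging is that of \cite{Weg81,SW86}. The dissipation inequality (\ref{subh}) is an infinitesimal form of Littlewood's subordination principle, and is related to the pointwise inequality of \cite{CC04}.

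Section 2 contains the construction, the precise form of (\ref{idea}), the results, and remarks on their scope. Section 3 collects the properties of Stieltjes transforms that we use. The proofs are in Section 4.

\section{Preliminaries and Main Results}

We multiply the matrix by a constant so that $\sigma(0)=2$. This only rescales $g$ and $E$. The letter $N$ always denotes the size $2^r$ of the matrix under discussion, and we write $N_r$ when several sizes occur together.

\subsection{The recursive construction}

Let $B(t)$ be the symmetric or Hermitian matrix Brownian motion with $\E|B_{xy}(t)|^2=t$ for $x\ne y$ and $\E B_{xx}(t)^2=2t/\beta$. Its law is invariant under orthogonal or unitary conjugation. Choose $r_*$ so large that (\ref{crit}) holds for $d\ge r_*$ and
$\sigma(r_*+1)<\min\{1/2,\sigma(1),\dots,\sigma(r_*)\}$.
Let $H_{r_*}$ be the Gaussian matrix of size $2^{r_*}$ with variances $\sigma(d)-\sigma(r_*+1)$ off the diagonal and $2-(2/\beta)\sigma(r_*+1)>1$ on it. For $r>r_*$ put
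\begin{equation}
H_r(t)=H_{r-1}\oplus H'_{r-1}+N^{-1/2}B(t),\qquad H_r=H_r(g/N),
\label{rec}
\end{equation}
where $H'_{r-1}$ is a copy of $H_{r-1}$ and the three matrices are independent. Since $\sigma(r)-\sigma(r+1)=g4^{-r}$, a comparison of variances shows that we may take $\widehat H_n=H_n(4g/(3N))$. So $\widehat H_n$ is reached in the steps $r=r_*+1,\dots,n$, and step $r$ has duration
$$
t_r=g_r/N,\qquad g\le g_r\le 2g.
$$

The diagonal of $H_r(t)$ contains a sum $V'_x+V''_x$ of centered Gaussian variables of variance $1/2$, independent of each other and of the rest of the matrix. Let $\zeta$ be the average of the $V''_x$ over all $N$ sites, and for any of our matrices put $H^\circ=H-\zeta$. Then $\zeta$ has variance $1/(2N)$ and is independent of $H^\circ$. The recursion becomes
\begin{equation}
H^\circ_r(t)=(H^\circ_{r-1}+\omega)\oplus(H'^{\,\circ}_{r-1}-\omega)+N^{-1/2}B(t),
\label{rec0}
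\end{equation}
where $\omega$ is half the difference of the two block averages. It is Gaussian with variance $1/(2N)$ and independent of the other terms.

All these laws are invariant under the automorphisms of the tree, which act transitively on the sites. Write $w_\lambda=|\psi_\lambda(1)|^2$. Integration over $\zeta$ gives a precise meaning to (\ref{Iq}):
\begin{equation}
Z_q(E)\equiv\rho_n(E)I_q(E)
=\sqrt{N/\pi}\;\E\sum_{\lambda\in{\rm spec}\,\widehat H_n^\circ}w_\lambda^q\,e^{-N(E-\lambda)^2},
\qquad Z_1=\rho_n .
\label{Z}
\end{equation}
Hence $I_q(E)=\langle w^{q-1}\rangle_E$ for a probability law $\langle\cdot\rangle_E$ on $w\in[0,1]$. It is the law of $|\psi(x)|^2$ when $\psi$ is an eigenvector at the energy $E$ and the site $x$ is drawn from $|\psi|^2$.

\subsection{The canonical product of a bordered matrix}

Let $M$ be a fixed symmetric or Hermitian matrix with eigenvalues $\mu_j$, and put
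$$
f(z)=\det(z-M),\qquad T(z)=-\frac{f'(z)}{f(z)}=\Tr(M-z)^{-1}.
$$
Let $\xi$ be Gaussian with mean $\lambda_0$ and variance $2s/\beta$. Let $b$ be an independent vector of independent centered real or complex Gaussian entries with $\E|b_j|^2=s$.

\begin{lem}\label{lem:product}
Let $q\ge1$ and $\eta^2\ge2qs/\beta$. For the eigenvectors of
$\left(\begin{smallmatrix}\xi&b^*\\ b&M\end{smallmatrix}\right)$
and any Borel set $S\subset\R$,
\begin{align*}
\E\sum_{\lambda\in S}|\psi_\lambda(1)|^{2q}
&\ge\frac1{4\sqrt s}\int_S\left|\frac{f(x)}{f(x+i\eta)}\right|^\beta\\
&\quad\times\exp\left\{-\frac{(x-\lambda_0+s\re T(x+i\eta))^2}{2s}
-\frac{s\im T(x+i\eta)}{2\eta}\right\}dx .
\end{align*}
\end{lem}

\begin{proof}
Put $\varphi(x)=x+b^*(M-x)^{-1}b$. A point $x\notin{\rm spec}\,M$ is an eigenvalue if and only if $\varphi(x)=\xi$. In that case $|\psi_x(1)|^2=1/\varphi'(x)$, where $\varphi'(x)=1+\|(M-x)^{-1}b\|^2$. Let $\gamma$ be the density of $\xi-\lambda_0$. The change of variables $\xi=\varphi(x)$ shows that the left side is at least
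$$
\int_S\E\big[\gamma(\varphi(x)-\lambda_0)\,\varphi'(x)^{1-q}\big]dx .
$$
Work in an eigenbasis of $M$ and put $d_j=\mu_j-x$. Then
$$
\varphi'(x)^{1-q}\ge\exp\Big\{-\frac{\beta\eta^2}{2s}\sum_j\frac{|b_j|^2}{d_j^2}\Big\}.
$$
The right side has expectation $\prod_j(1+\eta^2/d_j^2)^{-\beta/2}=|f(x)/f(x+i\eta)|^\beta$. Under the law tilted by it, the $b_j$ are independent Gaussian variables with $\E|b_j|^2=sd_j^2/(d_j^2+\eta^2)$. So $\varphi(x)$ has tilted mean $x+s\re T(x+i\eta)$ and tilted variance
$$
\frac{2s^2}\beta\sum_j\frac{d_j^2}{(d_j^2+\eta^2)^2}\le\frac{2s^2}{\beta\eta}\im T(x+i\eta).
$$
Apply Jensen's inequality to $\gamma(y)=\sqrt{\beta/(4\pi s)}\,e^{-\beta y^2/(4s)}$ under the tilted law.
\end{proof}

\subsection{Statement of results}

The bulk of the spectrum is defined through the following fact.

\begin{prop}\label{prop:dos}
The densities $\rho_n$, and the mean eigenvalue densities of the $H_n$, converge uniformly on $\R$ to a bounded continuous probability density $\rho$.
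\end{prop}

The set $\{\rho>0\}$ is therefore open and carries the whole density of states. We bound the moments from both sides.

\begin{thm}\label{thm:lower}
There are $C$ and $q_1$, depending only on $g$, such that for every $E\in\R$ and $q\ge q_1$,
$$
Z_q(E)\ge N^{-C\sqrt q}\qquad\mbox{for all sufficiently large } n .
$$
\end{thm}

\begin{thm}\label{thm:upper}
Let $\rho(E)>0$. There are $c>0$ and $q_2$, depending only on $g$ and $\rho(E)$, such that for every $q\ge q_2$,
$$
Z_q(E)\le N^{-c\sqrt q}\qquad\mbox{for all sufficiently large } n .
$$
\end{thm}

Together they give our main theorem.

\begin{thm}\label{thm:main}
Let $\beta\in\{1,2\}$, let $\sigma$ be any positive profile satisfying (\ref{crit}), and let $\rho(E)>0$. There are positive constants $c,C,\alpha_0$, depending only on $g$ and $\rho(E)$, with the following properties.

\noindent{\rm(i)} For every $q>1$,
$$
\frac c{\sqrt q}\le\liminf_{n\to\infty}D_{q,n}(E)\le\limsup_{n\to\infty}D_{q,n}(E)\le\frac C{\sqrt q}.
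$$

\noindent{\rm(ii)} For every $0<\alpha<\alpha_0$ and all sufficiently large $n$,
$$
N^{-C/\alpha}\le\big\langle{\bf 1}(w\ge N^{-\alpha})\big\rangle_E\le N^{-c/\alpha}.
$$
\end{thm}

\subsection{Remarks on the Scope of the Results}

(1) The functions $\tau_n(q)=(q-1)D_{q,n}$ are concave, nondecreasing and bounded by $q-1$. So every subsequence has a further subsequence along which they converge on $(1,\infty)$. By (i), every limit satisfies $\tau(q)\asymp\sqrt q$ for $q\ge2$. It is unbounded and its slope tends to zero, so it has infinitely many distinct slopes. By concavity, $\tau(q)/(q-1)$ is strictly decreasing for all large $q$.

\medskip\noindent
(2) It follows that the parabolic law $\tau(q)=(q-1)(1-\gamma q)$ is not exact at any bandwidth. Also $\tau$ never becomes constant beyond a finite $q$, which is the {\it termination} of the spectrum discussed in \cite{EM08}. Part (ii) is the corresponding statement about the singularity spectrum, which diverges like $-1/\alpha$ as $\alpha\to0$.

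\medskip\noindent
(3) The proofs apply without change to $H_n$ in place of $\widehat H_n$. They therefore cover the ensemble of \cite{vSW19} at $\epsilon=0$, which is (\ref{rec}) with $r_*=0$ and $g=1$.

\medskip\noindent
(4) We do not prove that $D_{q,n}$ converges; the bounds hold for all its limit points. The results concern the averaged moments (\ref{Iq}) with $q>1$, which for large $q$ are governed by rare eigenvectors. We do not determine the exponents of a typical eigenvector, and we do not treat the non-hierarchical band matrices.

\section{Properties of the Stieltjes Transforms}

For $H=H_r(t)$ with $t\le2g/N$, and $z=x+iy$ with $y>0$, put
$$
G=(H-z)^{-1},\quad u=\im G_{11},\quad m=\frac1N\Tr G,\quad v=\im m,
$$
$$
X=Nyv=\sum_\lambda\frac{y^2}{(\lambda-x)^2+y^2}.
$$
The quantity $X$ is a smoothed count of eigenvalues. It is additive under direct sums.

\subsection{Harmonic estimates}

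A positive harmonic function $F$ on the upper half-plane satisfies
\begin{equation}
|\nabla F|\le F/y,\qquad|\partial_x^2F|\le2F/y^2 .
\label{harn}
\end{equation}
In particular $yF(x+iy)$ is nondecreasing in $y$. Likewise the Stieltjes transform $T$ of a positive measure satisfies $|T'|\le\im T/y$ and $|T''|\le2\im T/y^2$.

Let $\Lambda$ be the symmetric operator
$$
\Lambda F(x)=\frac1\pi\int_0^\infty\frac{2F(x)-F(x+h)-F(x-h)}{h^2}\,dh ,
$$
so that $-\Lambda$ generates the Poisson semigroup. We have $\partial_x\re m=\partial_yv=-\Lambda v$. A smooth bounded subharmonic function $F$ on $\{y\ge\eta\}$ lies below the Poisson integral of its boundary values. Therefore
\begin{equation}
\partial_yF+\Lambda F\le0\qquad\mbox{on } y=\eta .
\label{subh}
\end{equation}

\subsection{It\^o formulas}

It\^o's formula gives
\begin{equation}
dG=-N^{-1/2}G\,dB\,G+\Big(mG'+\Big(\frac1\beta-\frac12\Big)\frac{G''}N\Big)dt,
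\label{ito}
\end{equation}
where primes denote derivatives in $z$. Put $\cT=(\re m)\,\partial_x+v\,\partial_y$. For $F=u$ and for $F=v$,
\begin{equation}
\mbox{the drift of } F \mbox{ equals } \cT F+\epsilon_F,\qquad|\epsilon_F|\le\frac F{Ny^2}.
\label{drift}
\end{equation}
Put $a=y\,\partial_yu/u\in[-1,1]$. The quadratic variations satisfy
\begin{equation}
d\langle v\rangle\le d\langle m,\bar m\rangle\le\frac{2v}{N^2y^3}\,dt,
\qquad
d\langle u\rangle\le\frac{4(1+a)u^2}{Ny^2}\,dt .
\label{qv}
\end{equation}
The first bound follows from $\sum_\lambda|\lambda-z|^{-4}\le Nv/y^3$. For the second, let $P$ be the projection on the site $1$ and put $A=GPG$. Then $\Tr AA^*=u^2/y^2$ and $\Tr A^2=(G_{11}')^2$. Write $yG'_{11}/u=a+ia'$, so that $a^2+a'^2\le1$. We obtain
$$
d\langle u\rangle=\frac2{\beta N}\Tr\Big(\frac{A-A^*}{2i}\Big)^2dt
=\frac{u^2(1-a^2+a'^2)}{\beta Ny^2}\,dt ,
$$
and $1-a^2+a'^2\le2(1-a^2)\le4(1+a)$.

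\subsection{Smoothing by the diagonal}

Parts (i) and (ii) of the next lemma are standard; the proof of (ii) follows \cite{vSW19}.

\begin{lem}\label{lem:smooth}
{\rm(i)} $\E v\le\sqrt\pi$ for all $y>0$, both for $H$ and for $H^\circ$.

\noindent{\rm(ii)} If $y\ge1/N$, then $\E e^{v}\le C$ and $\|m\|_{L^k}\le C_k\,r$ for every $k\geq 1$.

\noindent{\rm(iii)} For any bounded measurable function $\Phi$ of the matrix and $k=1,2$,
$$
|\partial_x^k\,\E\Phi(H-x)|\le CN^{k/2}\|\Phi(H-x)\|_{L^2}.
$$
\end{lem}

\begin{proof}
Fix everything except $V'_j$. Then $G_{jj}=1/(V'_j-z')$ with $\im z'>0$, and $V'_j$ has a density bounded by $\pi^{-1/2}$. So the average of $\im G_{jj}$ over $V'_j$ is at most $\sqrt\pi$, which gives (i). By interlacing, $X$ changes by at most $2$ when $V'_j$ varies. Hence, for $0\le\theta\le1$,
$$
\partial_\theta\,\E e^{\theta X}=y\sum_j\E\big[\im G_{jj}\,e^{\theta X}\big]\le\sqrt\pi\,e^2Ny\,\E e^{\theta X}.
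$$
Integrating up to $\theta=1/(Ny)$ bounds $\E e^v$. For $y\le1$ we have $|m(x+iy)|\le1+\int_y^1v(x+iy')\,dy'/y'$, and for $y\ge 1$ we have $|m|\le 1$. This completes (ii). For (iii), write $H-x=H^\circ+(\zeta-x)$, differentiate the Gaussian density of $\zeta$, and use the Schwarz inequality.
\end{proof}

\section{Proof of Results}

\subsection{Proof of Proposition \ref{prop:dos}}

Let $\rho_{r,t}$ be the mean eigenvalue density of $H_r(t)$. By Lemma \ref{lem:smooth} (i), it is the convolution of a density bounded by $\pi^{-1/2}$ with the law of $\zeta$. So it is bounded by $\pi^{-1/2}$ and is $C\sqrt N$-Lipschitz. Consequently
$$
|\pi\rho_{r,t}(x)-\E v(x+i/N)|\le CrN^{-1/2}.
$$
By (\ref{ito}) and Lemma \ref{lem:smooth} (ii) and (iii), at $z=x+i/N$,
$$
\partial_t\E m=\frac12\partial_x\E m^2+\Big(\frac1\beta-\frac12\Big)\frac{\partial_x^2\E m}N=O(r^2\sqrt N).
$$
Therefore $\sup_x|\rho_{r,t}-\rho_{r,0}|\le C(1+g)r^2N^{-1/2}$ for $t\le2g/N$. Now $\rho_{r,0}$ is the density of $H_{r-1}$, and the bound is summable in $r$. This proves uniform convergence. No mass escapes, since $N^{-1}\E\Tr H_r^2$ is bounded. \qed

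\subsection{Proof of Theorem \ref{thm:lower}}

In this subsection $c$ and $C$ depend only on $g$, and $q$ is large in terms of $g$. Put
$$
\eta=2\sqrt{qg},\qquad\ell=\sqrt\eta,\qquad K=200\,\eta .
$$
For a matrix $M$ with $T(z)=\Tr(M-z)^{-1}$, define
\begin{equation}
\cR(M;z)=\int_0^\eta\im T(z+iy)\sqrt{\eta/y}\;dy .
\label{R}
\end{equation}
Without the factor $\sqrt{\eta/y}$ this would be $\log|f(z+i\eta)/f(z)|$, the logarithm of the canonical product. The factor makes $\cR$ contract when the spectrum is dilated. Note that $\cR$ is positive and harmonic in $z$, and is a sum of contributions of the individual eigenvalues.

If $\im z=2\ell$ and $\cR(M;z)\le K$, then
\begin{equation}
\im T(z)+|T(z+iy)-T(z)|\le C\eta^{1/4},\qquad0\le y\le\eta .
\label{osc}
\end{equation}
Indeed, $\im T(z+iy)\ge\frac23\im T(z)$ for $y\le\ell$, so $\im T(z)\le K/\sqrt{\eta\ell}$. Also $|T'(z+iy)|\le\im T(z+iy)/\sqrt{\ell y}$, whose integral over $[0,\eta]$ is at most $K/\sqrt{\eta\ell}=200\,\eta^{1/4}$.

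Let $H^\circ$ be the matrix $H_r^\circ(t_r)$ at the end of step $r$. We call an eigenvalue $\lambda$ of $H^\circ$ {\it regular} if
$$
|\lambda-E|\le(2g+2)N^{-1/2}\qquad\mbox{and}\qquad\cR(NH^\circ;N\lambda+i\ell)\le K .
$$
The next lemma says that regularity can be passed on at a cost $e^{-C\sqrt q}$, whatever the past history.

\begin{lem}\label{lem:step}
Let $r$ be large in terms of $q$ and $g$. Fix any value of $H^\circ_{r-1}$ that has a regular eigenvalue $\lambda$, with eigenvector $\psi$. Then, at the end of step $r$,
$$
\E\Big[\sum_{\lambda'\ {\rm regular}}|\langle\psi_{\lambda'},\psi\oplus0\rangle|^{2q}\,\Big|\,H^\circ_{r-1}\Big]\ge e^{-C\sqrt q}.
$$
\end{lem}

\begin{proof}
{\it Step 1: the initial configuration.}
With probability at least $c$, the variable $\omega$ in (\ref{rec0}) satisfies $|\lambda+\omega-E|\le N^{-1/2}$. Fix such an $\omega$ and put $\lambda_0=N(\lambda+\omega)$ and $s=g_r$. In an orthonormal basis that starts with $\psi\oplus0$,
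$$
NH^\circ=\begin{pmatrix}\xi&b^*\\ b&M_s\end{pmatrix},\qquad M_t=M_0+B(t).
$$
Here $M_0$ is $N$ times the direct sum in (\ref{rec0}), restricted to the complement of $\psi\oplus0$. The pair $(\xi,b)$ is as in Lemma \ref{lem:product} and is independent of the process $M_t$. Let $T_t$ be the trace of the resolvent of $M_t$, and put $z_0=\lambda_0+2i\ell$.

In these units the spectrum of the first block is twice as wide as it was at level $r-1$. The substitution $y\to2y$ in (\ref{R}) and the regularity of $\lambda$ show that this block contributes at most $K/\sqrt2$ to $\cR(M_0;z_0)$. By Lemma \ref{lem:smooth} (i), the second block contributes at most $\sqrt\pi/2$ to $\E\im T_0$, and hence at most $2\eta$ to $\E\cR$. Thus
$$
\E\,\cR(M_0;z_0)\le0.72K .
$$

{\it Step 2: the drifting frame.}
Let $z_t=x_t+2i\ell$, where $x_0=\lambda_0$ and
$$
\dot x_t=-\re T_t(z_t).
$$
By It\^o's formula, for $y\ge0$ the drift of $T_t(z_t+iy)$ is
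\begin{equation}
\big(T_t(z_t+iy)-\re T_t(z_t)\big)T_t'(z_t+iy)+\Big(\frac1\beta-\frac12\Big)T_t''(z_t+iy).
\label{frame}
\end{equation}
The real part of $T_t$ now enters only through a difference. Let $t_*$ be the first time at which $\cR(M_t;z_t)\ge0.8K$. For $t<t_*$ and $y\le\eta$, the bound (\ref{osc}) shows that (\ref{frame}) has modulus at most
$$
\big(C\eta^{1/4}/\ell+1/\ell^2\big)\im T_t(z_t+iy)\le C\eta^{-1/4}\im T_t(z_t+iy).
$$
So $\cR(M_t;z_t)$ has drift at most $C\eta^{-1/4}K$ before $t_*$. Its expectation at time $s\wedge t_*$ is therefore at most $0.73K$, and the probability that $t_*\le s$ is at most $73/80$.

Before $t_*$, the drift of $T_t(z_t)$ is bounded by $C$. So is the rate of its quadratic variation, which is at most $2\im T_t(z_t)/(2\ell)^3$. By Doob's inequality, $T_t(z_t)$ stays within $C$ of $T_0(z_0)$ up to time $s\wedge t_*$, with probability at least $0.99$. Hence the following holds with probability at least $1/20$:
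\begin{equation}
\cR(M_s;z_s)\le0.8K,\quad|x_s-\lambda_0+s\re T_s(z_s)|\le C,\quad|x_s-\lambda_0|\le2g\sqrt N+C .
\label{good}
\end{equation}
For the last inequality we used $|T_0(z_0)|^2\le N\im T_0(z_0)/(2\ell)\le N$.

{\it Step 3: the choice of the new eigenvalue.}
Assume (\ref{good}), and write $T=T_s$ and $f(z)=\det(z-M_s)$. Let $\nu$ be the Cauchy law with center $x_s$ and width $\ell$. By the Poisson formula,
$$
\int\cR(M_s;x+i\ell)\,\nu(dx)=\cR(M_s;z_s)\le0.8K .
$$
In the same way,
$$
\int\log\left|\frac{f(x+i\eta)}{f(x)}\right|\nu(dx)=\int_0^\eta\im T(x_s+i\ell+iy)\,dy\le2\cR(M_s;z_s)\le2K ,
$$
and the integrand on the left is nonnegative. Let $S$ be the set of $x$ such that
$$
\cR(M_s;x+i\ell)\le0.9K,\qquad\log|f(x+i\eta)/f(x)|\le80K,\qquad|x-x_s|\le40\ell .
$$
Markov's inequality gives $\nu(S)\ge\frac19-\frac1{40}-\frac1{20\pi}>\frac1{15}$. So $S$ has Lebesgue measure at least $\pi\ell/15\ge1$.

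Every eigenvalue of $NH^\circ$ in $S$ is $N$ times a regular eigenvalue. Indeed, the contribution of an eigenvalue $\mu$ to $\cR(\,\cdot\,;x+i\ell)$ decreases with $|\mu-x|$ and is at most $\pi\sqrt{\eta/\ell}$. By interlacing,
$$
\cR(NH^\circ;x+i\ell)\le0.9K+2\pi\sqrt{\eta/\ell}\le K,\qquad x\in S .
$$
Also $|x-NE|\le(2g+2)\sqrt N$, by (\ref{good}) and the choice of $\omega$.

{\it Step 4: the cost.}
Let $x\in S$. By (\ref{osc}), $|T(x_s+i\eta)-T(z_s)|$ and $\im T(x_s+i\eta)$ are at most $C\eta^{1/4}$. Since $|x-x_s|\le\eta$, the estimate $|T'|\le\im T/\eta$ on the line of height $\eta$ gives the same bounds with $x+i\eta$ in place of $x_s+i\eta$. With (\ref{good}) we obtain
$$
|x-\lambda_0+s\re T(x+i\eta)|\le41\ell,\qquad\im T(x+i\eta)\le C\eta^{1/4}.
$$
We have $\eta^2\ge2qs/\beta$, and $S$ is independent of $(\xi,b)$. So Lemma \ref{lem:product} applies, and its integrand is at least $e^{-C\eta}$ on $S$. Multiply by the probabilities from Steps 1 and 2.
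\end{proof}

\noindent{\it Proof of Theorem \ref{thm:lower}.}
Let $A_r=\E\sum_{\lambda\ {\rm regular}}w_\lambda^q$ at the end of step $r$. Condition on the two blocks and on $\omega$. Let $O$ be the matrix that multiplies each eigenvector $\psi_\lambda$ of $H^\circ_{r-1}$ by an independent random sign, and is the identity on the second block. Conjugation by $O$ preserves the conditional law of the matrix (\ref{rec0}) and does not change its spectrum. Hence, in computing $A_r$, we may replace the first basis vector $e_1$ by $Oe_1$. For any vector $\psi'$, Jensen's inequality for the average over the signs gives
$$
\E_O|\langle\psi',Oe_1\rangle|^{2q}
\ge\Big(\sum_\lambda w_\lambda|\langle\psi',\psi_\lambda\oplus0\rangle|^2\Big)^q
\ge\sum_\lambda w_\lambda^q\,|\langle\psi',\psi_\lambda\oplus0\rangle|^{2q}.
$$
Keep only the regular $\lambda$ and apply Lemma \ref{lem:step} to each of them. We obtain $A_r\ge e^{-C\sqrt q}A_{r-1}$ for $r>r_1$, where $r_1$ does not depend on $n$.

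Moreover $A_{r_1}>0$. The law of $H^\circ_{r_1}$ has a positive density, so with positive probability it is close to a diagonal matrix whose first entry is $E$ and whose other entries are very far from $E$. The eigenvalue near $E$ is then regular, because its own contribution to $\cR$ is at most $\pi\sqrt{\eta/\ell}<K/2$. Finally, (\ref{Z}) gives $Z_q(E)\ge cA_n$. \qed

\subsection{Proof of Theorem \ref{thm:upper}}

We first show that a window of $L$ level spacings is exponentially unlikely to be nearly empty.

\begin{lem}\label{lem:tail}
Suppose that $\rho\ge\rho_0>0$ on a set $\Delta$. There is $c=c(g,\rho_0)>0$ such that, for every $L\ge1$, the variable $X$ of the matrix $H_r$ satisfies
$$
\limsup_{r\to\infty}\,\sup_{x\in\Delta}\,\E\exp\{-X(x+iL/N_r)\}\le e^{-cL}.
$$
\end{lem}

\begin{proof}
Fix $z=x+iy$ with $y=L/N_r$. Choose $k$ with $2^k\le L<2^{k+1}$, so that $1\le N_{r-k}\,y<2$. We follow $\E e^{-\theta X}$ through the steps $j=r-k+1,\dots,r$. Start with $\theta=e^{-g}$ and let $\dot\theta=2\theta/(N_jy^2)$ during step $j$. The total increase of $\log\theta$ is $\sum_j2g/(N_jy)^2\le g$, so $\theta\le1$ throughout.

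At a given time write $e^{-\theta X}=F(v)$, where $F(v)=e^{-\theta Nyv}$ and the number $\theta Ny$ is held fixed under differentiation in $z$. Let $\Gamma(0)=0$ and $\Gamma'(v)=vF'(v)-F(v)$. Then $|\Gamma'|\le2$ and $\Gamma''(v)=vF''(v)\ge0$. Since $\partial_x\re m=\partial_yv$,
$$
\cT F(v)=\partial_x\big(F(v)\re m\big)+\partial_y\Gamma(v).
$$
By Lemma \ref{lem:smooth}, the first term has expectation $O(j\sqrt N)$. The function $\E\Gamma(v)$ is bounded and subharmonic, because $\Gamma$ is convex. Its second derivative in $x$ is $O(N)$, again by Lemma \ref{lem:smooth}. So (\ref{subh}) gives
$$
\partial_y\E\Gamma(v)\le-\Lambda\,\E\Gamma(v)\le C\int_0^\infty\frac{\min(Nh^2,1)}{h^2}\,dh\le C\sqrt N .
$$
By (\ref{drift}) and (\ref{qv}), the remaining terms in the drift of $e^{-\theta X}$ add up to at most
$$
\Big(-\dot\theta+\frac{\theta+\theta^2}{Ny^2}\Big)Xe^{-\theta X}\le0 .
$$
Therefore $\E e^{-\theta X}$ increases by $O(jN_j^{-1/2})$ at most during step $j$. The direct sum at the start of each step squares it. Writing $X_j$ for the variable $X(z)$ of $H_j$, we conclude that
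$$
\E e^{-X_r}\le\big(\E\exp\{-e^{-g}X_{r-k}\}\big)^{2^k}+o(1),\qquad r\to\infty,
$$
uniformly in $x$. Proposition \ref{prop:dos} gives $\E X_{r-k}\ge\pi\rho_0-o(1)$ on $\Delta$, and Lemma \ref{lem:smooth} (ii) gives $\E X_{r-k}^2\le C$. So $X_{r-k}\ge\rho_0$ with probability bounded below, and the expectation in parentheses is at most $e^{-c}$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:upper}.}
Put $\Delta_k=[E-k\delta,E+k\delta]$, with $\delta>0$ so small that $\rho\ge\rho(E)/2$ on $\Delta_3$. Let $\chi$ be the Poisson extension of a smooth function with values in $[0,1]$ that vanishes on $\Delta_2$ and equals $1$ outside $\Delta_3$. Below, $C_*$ denotes constants that may depend on $q$ and $\delta$, but not on $r$ or $n$. In particular $|\nabla\chi|\le C_*/(1+x^2)$. The constant $c$ depends only on $g$ and $\rho(E)$. We take $q$ large, and then $r$ large in terms of $q$ and $\delta$.

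{\it Step 1: the functional.}
Put $p=q/16$, $L=\sqrt{24qg}$ and $\kappa_0=g/(8L)$. During step $r$, let $s=t/t_r\in[0,1]$ and
$$
\eta=2^{1-s}\frac LN,\qquad\kappa=4^{1-s}\kappa_0,\qquad R=N^{1/4}.
$$
The height $\eta$ is continuous from one step to the next. Define
\begin{equation}
Y=1+\kappa v+R\chi,\qquad\Psi=(\eta u)^qY^{-p},\qquad Q=\E\int_\R\Psi(x+i\eta)\,dx .
\label{Psi}
\end{equation}
On the line $y=\eta$ we have $\Psi\le\eta u\le1$, and $\int\eta u\,dx=\pi\eta$. This justifies the integrations over $x$ below. In $\partial_y\Psi$ the prefactor $\eta^q$ is held fixed.

The function $(u,Y)\mapsto u^qY^{-p}$ is convex, because $q\ge p+1$. So $\Psi$ is bounded and subharmonic on $\{y\ge\eta\}$, and (\ref{subh}) applies to it. We need a stronger inequality where $a=\eta\,\partial_yu/u$ is negative. By (\ref{harn}), $\partial_x^2\log\Psi\ge-4q/\eta^2$, and so
$$
\Psi(x+h+i\eta)+\Psi(x-h+i\eta)\ge2\Psi(x+i\eta)\,e^{-2qh^2/\eta^2}.
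$$
This gives $\Lambda\Psi\le2\sqrt q\,\Psi/\eta$. Also $\partial_y\Psi\le(qa+p)\Psi/\eta$ by (\ref{harn}). For large $q$ we obtain
\begin{equation}
\partial_y\Psi+\Lambda\Psi\le-\frac q{4\eta}\,\Psi\,{\bf 1}(a<-1/2).
\label{diss}
\end{equation}

{\it Step 2: the evolution within a step.}
The drift of $\Psi(x+i\eta)$ per unit of $s$ is the sum of the following five terms.

\medskip\noindent
(a) The transport term $t_r\cT\Psi$. Integration by parts and the symmetry of $\Lambda$ give
$$
\int\cT\Psi\,dx=\int\big(\Psi\,\Lambda v+v\,\partial_y\Psi\big)dx=\int v\,(\Lambda\Psi+\partial_y\Psi)\,dx .
$$
So $\re m$ drops out. Since $t_r/\eta\ge g/(2L)\ge\kappa$, the inequality (\ref{diss}) bounds the integral of this term by
$$
-\frac q4\int\kappa v\,\Psi\,{\bf 1}(a<-1/2)\,dx .
$$

\noindent
(b) A correction, because $\chi$ is not transported. It is at most $\phi\Psi$, where $\phi=C_*Rt_r|m|/(1+x^2)$. With $k=\lceil2q\rceil$ we have $\phi\Psi\le\Psi+\phi^k$. By Lemma \ref{lem:smooth} (ii),
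$$
\E\int\phi^k\,dx\le C_*(rN^{-3/4})^k\le C_*N^{-q}.
$$

\noindent
(c) The terms due to the change of $\eta$ and $\kappa$. They equal
$$
(\log2)\Big[-q(1+a)+p\,\frac{\eta\,\partial_yY}Y+2p\,\frac{\kappa v}Y\Big]\Psi .
$$
By (\ref{harn}), the bracket is at most $-q(1+a)+3p\kappa v/Y+C_*R\eta$, and $R\eta\to0$.

\medskip\noindent
(d) The second-order It\^o terms. Per unit of $t$ they are at most $q^2\Psi$ times the rate of $d\langle u\rangle/u^2+d\langle Y\rangle/Y^2$. Use (\ref{qv}) and $\kappa v\le Y^2$. Per unit of $s$ they are at most
$$
\Big[\frac{8q^2g(1+a)}{L^2}+\frac{4q^2g\kappa}{L^3}\Big]\Psi\le\Big[\frac q3(1+a)+\frac1{288}\Big]\Psi .
$$

\noindent
(e) The terms $\epsilon_u$ and $\epsilon_v$ of (\ref{drift}). They contribute at most $2g(q+p)\Psi/L^2\le\Psi/11$.

\medskip
Since $1/3<\frac12\log2$, the parts of (c) and (d) that are proportional to $1+a$ add up to at most $-\frac12(\log2)\,q(1+a)\Psi$. It remains to absorb the positive term $\frac3{16}(\log2)\,q\,(\kappa v/Y)\Psi$ of (c). Where $a\ge-1/2$, it is absorbed by the negative term just found, because $\kappa v\le Y$. Where $a<-1/2$, it is absorbed by (a), because $Y\ge1$. Thus
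\begin{equation}
\frac{dQ}{ds}\le2Q+C_*N^{-q}.
\label{within}
\end{equation}

{\it Step 3: the gain from the direct sum.}
Pass from the end of step $r-1$ to the start of step $r$. Neither $\eta$ nor $u$ changes. Let $v_1$ and $v_2$ be the functions $v$ of the two blocks. Then $Y$ changes from $Y_-$ to $Y_+$, where
$$
Y_-=1+\kappa_0v_1+N_{r-1}^{1/4}\chi,\qquad
Y_+=(1+2\kappa_0v_2)+2\kappa_0v_1+2^{1/4}N_{r-1}^{1/4}\chi .
$$
Hence $Y_+/Y_-\ge\min(2^{1/4},1+2\kappa_0v_2)$, and
$$
(Y_+/Y_-)^{-p}\le2^{-p/4}+e^{-p\kappa_0v_2}.
$$
The variable $X$ of the second block at the height $\eta=L/N_{r-1}$ is $Lv_2$, so $p\kappa_0v_2=X/3072$. This block is independent of the first. For $x\in\Delta_3$, Lemma \ref{lem:tail} and Jensen's inequality bound the expectation of the last term by $2e^{-cL}$.

For $x\notin\Delta_3$ we have $\chi\ge1/2$. Then $Y_-$ is large, and $Y_+\ge1+2^{1/4}(Y_--1)\ge2^{1/8}Y_-$.

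In both cases the conditional expectation of $(Y_+/Y_-)^{-p}$, given the first block, is at most $e^{-c\sqrt q}$. We may assume that $c\le1/2$. Let $Q_r$ be the value of $Q$ at the end of step $r$. With (\ref{within}) we obtain, for all large $r$,
$$
Q_r\le e^{2-c\sqrt q}\,Q_{r-1}+C_*2^{-qr}.
$$
Therefore $Q_n\le C_*e^{(2-c\sqrt q)n}$.

{\it Step 4: return to the eigenvectors.}
Consider $\widehat H_n$ and $\eta=L/N$. We have
$$
(\eta u)^q\ge2^{-q}\sum_\lambda w_\lambda^q\,{\bf 1}(|x-\lambda|\le\eta).
$$
On $\Delta_2$ we have $\chi\le C_*\eta$, so $Y\le C_*n^2$ unless $v>n^2$. By Lemma \ref{lem:smooth} (ii), the latter event has probability at most $Ce^{-n^2}$. Thus
$$
\E\sum_{\lambda\in\Delta_1}w_\lambda^q\le\frac{2^q}\eta\,\E\int_{\Delta_2}(\eta u)^q\,dx\le C_*N\big(n^{2p}Q_n+e^{-n^2}\big).
$$
In (\ref{Z}), separate the eigenvalues of $\widehat H^\circ_n$ within $\delta/2$ of $E$ from the others. The former lie in $\Delta_1$ after the shift by $\zeta$ whenever $|\zeta|\le\delta/2$. This event is independent of $\widehat H^\circ_n$ and has probability at least $1/2$. So, for large $n$,
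$$
Z_q(E)\le\sqrt N\Big(2\,\E\sum_{\lambda\in\Delta_1}w_\lambda^q+e^{-N\delta^2/4}\Big)\le N^{5-c\sqrt q}.
$$
For $q\ge(10/c)^2$ the exponent is at most $-c\sqrt q/2$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

By Proposition \ref{prop:dos}, $\rho_n(E)\to\rho(E)\in(0,\infty)$. Put $q_0=\max(q_1,q_2,2)$. After an adjustment of the constants, Theorems \ref{thm:lower} and \ref{thm:upper} give, for each $q\ge q_0$ and all large $n$,
\begin{equation}
N^{-C\sqrt q}\le\langle w^{q-1}\rangle_E\le N^{-c\sqrt q}.
\label{both}
\end{equation}

(i) For $q\ge q_0$ the claim follows from (\ref{both}). By Jensen's inequality, $D_{q,n}$ is nonincreasing in $q$. Also $D_{q,n}\le1$, since $\sum_x|\psi(x)|^{2q}\ge N^{1-q}$. So $D_{q_0,n}\le D_{q,n}\le1$ for $1<q<q_0$, and the claim extends to these $q$ with new constants.

(ii) Put $\Pi=\langle{\bf 1}(w\ge N^{-\alpha})\rangle_E$. Markov's inequality and (\ref{both}) give $\Pi\le N^{\alpha q-c\sqrt q}$. With $q=(c/(2\alpha))^2$ this is $N^{-c^2/(4\alpha)}$. On the other hand,
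$$
N^{-C\sqrt q}\le\langle w^{q-1}\rangle_E\le N^{-\alpha(q-1)}+\Pi .
$$
With $q=(4C/\alpha)^2$ we have $\alpha(q-1)\ge2C\sqrt q$, and so $\Pi\ge\frac12N^{-4C^2/\alpha}$ for large $n$. Both values of $q$ exceed $q_0$ when $\alpha$ is small. \qed

\end{document}
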